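\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\st}{\stackrel{st}{\hookrightarrow}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Stable symplectic embeddings of ellipsoids in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
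\keywords{symplectic embedding, symplectic ellipsoid, Ekeland--Hofer capacity, toric domain, positive current}
\begin{abstract}
We show that the Ekeland--Hofer capacities decide, up to a shift of the index by one, whether an ellipsoid $X\subset\C^n$ embeds into an ellipsoid $X'\subset \C^n$ after sufficiently many large Euclidean factors are added. The inequalities $c_k(X)\le c_k(X')$ are necessary, and the inequalities $c_{k+1}(X)\le c_k(X')$ are sufficient. The same holds, with the Gutt--Hutchings capacities, for any concave toric domain $X$ and convex toric domain $X'$. For $n\ge3$ we find the smallest ball into which an ellipsoid with two axis lengths stably embeds; for $E(1,a,\dots,a)$ the answer is an infinite staircase with limit $n+1$. The embeddings come from a duality between taming forms and positive currents.
\end{abstract}
\maketitle

\section{Introduction.}

Up to a linear symplectic map, an ellipsoid in $(\C^n,\om_0)$ has the form
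$$
E(a_1,\dots,a_n):=\Bigl\{\sum \pi|z_i|^2/a_i\le 1\Bigr\}.
$$
We call the $a_i$ its axes, put $B^{2n}(A):=E(A,\dots,A)$, and write $\la X$ for a domain $X$ with all areas multiplied by $\la$. Embeddings of domains are always symplectic. The Ekeland--Hofer capacities $c_1\le c_2\le\dots$ of an ellipsoid are the positive multiples of its axes, listed with repetitions.

Cieliebak, Hofer, Latschev and Schlenk \cite[Problem 15]{CHLS} asked whether these numbers and the volume decide when one ellipsoid embeds into another. McDuff \cite{M} showed that in dimension $4$ they do not, and reduced the $4$-dimensional problem to ball packing. This led to a numerical criterion for ellipsoids \cite{M2}, which Cristofaro-Gardiner \cite{CG} extended to embeddings of concave into convex toric domains. All these embeddings come from inflation along curves supplied by Seiberg--Witten theory, a method confined to dimension $4$.

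In this paper we prove a numerical criterion that holds in every dimension. It concerns the following stable form of the problem, in which volume plays no role.

\begin{defn}\label{def:st}\rm
A compact star-shaped domain $X\subset\C^n$ {\it stably embeds} into a $2n$-dimensional symplectic manifold $U$, written $X\st U$, if for all $\la<1$ and $R>0$ there is $N$ such that $\la X\times B^{2N}(R)$ embeds into $U\times\C^N$.
\end{defn}

Let $\mu(z)=\pi(|z_1|^2,\dots,|z_n|^2)$, and let $\Omega\subset\R^n_+:=[0,\infty)^n$ be a compact domain containing a neighborhood of $0$. The toric domain $X=\mu^{-1}(\Omega)$ is {\it concave} if $\R^n_+\smallsetminus\Omega$ is convex; we then denote the closure of this set by $P_X$. It is {\it convex} if $\Omega$ is convex and is preserved by decreasing any coordinate. Ellipsoids are both. Gutt and Hutchings \cite{GH} defined capacities $c_k$ of star-shaped domains that extend those above, and proved that
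\begin{align}
c_k(X)&=\max\Bigl\{\min_{\xi\in P_X}\langle v,\xi\rangle : v\in\Z^n_{>0},\ \textstyle\sum (v_i-1)=k-1\Bigr\}&&(X\text{ concave}),\label{eq:cave}\\
c_k(X)&=\min\Bigl\{\max_{\xi\in\Omega}\langle v,\xi\rangle : v\in\Z^n_{\ge0},\ \textstyle\sum v_i=k\Bigr\}&&(X\text{ convex}).\label{eq:vex}
\end{align}

\begin{thm}\label{thm:main}
Let $X$ be a concave and $X'$ a convex toric domain in $\C^n$.

\smallskip\noindent{\rm (i)} If $X\st X'$, then $c_k(X)\le c_k(X')$ for all $k$.

\smallskip\noindent{\rm (ii)} If $c_{k+1}(X)\le c_k(X')$ for all $k$, then $X\st X'$.

\smallskip\noindent{\rm (iii)} More generally, $X\st X'$ provided that, for all $s\ge1$ and $k_1,\dots,k_s\ge1$,
\begin{equation}\label{eq:crit}
c_{k_1+\dots+k_s+s-1}(X)\le c_{k_1}(X')+\dots+c_{k_s}(X').
\end{equation}
\end{thm}

Part (i) follows quickly from \cite{GH}; the content lies in the existence statements. For ellipsoids, (\ref{eq:crit}) says that every formal index zero sphere with $s$ positive ends on $\partial X'$ and one negative end on $\partial X$ has nonnegative energy. These are the curves behind Siegel's stable obstructions \cite{S}.

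The shift in (ii) cannot be dropped (see Theorem \ref{thm:ball}), but it disappears if we may add the same axes to both sides. Write $E\oplus F$ for the ellipsoid whose axes are those of $E$ together with those of $F$. The next result is a stable sense in which the question of \cite{CHLS} has a positive answer.

\begin{cor}\label{cor:cat}
Two ellipsoids $E,E'\subset\C^n$ satisfy $c_k(E)\le c_k(E')$ for all $k$ if and only if for every $\la<1$ there is an ellipsoid $F$ with $(\la E)\oplus F\st E'\oplus F$.
\end{cor}

Now take the target to be a ball, and put $c^{st}(X):=\inf\{A: X\st B^{2n}(A)\}$. We have $c_k(B^{2n}(1))=\lceil k/n\rceil$, and $\sum\lceil k_l/n\rceil=d$ implies $\sum k_l+s\le(n+1)d$. Hence Theorem \ref{thm:main} and the subadditivity of $c_k(X)$ (see \S\ref{ss:proofs}) give, for every concave $X$,
\begin{equation}\label{eq:ball}
c_n(X)\;\le\; c^{st}(X)\;\le\;\sup_{d\ge1}\frac{c_{(n+1)d-1}(X)}d\;\le\; c_{n+1}(X).
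\end{equation}
The middle inequality is often sharp.

\begin{thm}\label{thm:ball}
Let $n\ge3$, and let $E\subset\C^n$ be an ellipsoid with at most two distinct axes, the larger being $a$. Then
$$
c^{st}(E)=\min\Bigl\{a,\ \sup_{d\ge1}\frac{c_{(n+1)d-1}(E)}{d}\Bigr\}.
$$
In particular, for $a\ge1$,
$$
c^{st}\bigl(E(1,a,\dots,a)\bigr)=\max_{d\ge1}\frac{\min\{a,\,(n+1)d-1\}}{d}.
$$
\end{thm}

The last function is an infinite staircase that increases to $n+1$.

\begin{rmk}\rm
(i) Stable flexibility was discovered by Guth \cite{Gu}. Sharp stable results for $n=2$ are due to Hind--Kerman \cite{HK}, Hind \cite{H}, Cristofaro-Gardiner--Hind--Siegel \cite{CGHS} and McDuff--Siegel \cite{MS2}, among others. For $X=E(1,a)$ the supremum in (\ref{eq:ball}) is Hind's folding bound $3a/(a+1)$, which by \cite{MS2} is optimal beyond the Fibonacci staircase. For $n\ge3$ there are stable obstructions \cite{S,MS1,F}. There are also sharp unstabilized constructions for special families: suspended and thin ellipsoids \cite{BH}, and ball packings \cite{O}. We know of no earlier existence theorem of comparable precision for arbitrary pairs of ellipsoids when $n\ge3$.

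\smallskip\noindent(ii) In the papers on stabilization just cited, $N$ is fixed and $R=\infty$. Definition \ref{def:st} is weaker, since $N$ may depend on $\la$ and $R$, and our proof gives no bound on $N$. We do not settle the problem for fixed $N$, nor the unstabilized problem. Also, (\ref{eq:crit}) is not always necessary: it fails for the identity map of a ball.
\end{rmk}

\head{The source of the embeddings.}
Theorem \ref{thm:main} is the toric case of a result about projective manifolds. Recall that a nonconstant map $u:\PP^1\to Z$ is {\it free} if $u^*TZ$ is generated by global sections. Its class $\beta$ then has $-K_Z\cdot\beta\ge2$, and meets every effective divisor nonnegatively.

\begin{thm}\label{thm:proj}
Let $Z$ be a connected projective manifold of complex dimension $n$ with a K\"ahler form $\om$, and let $U\subset Z$ be a nonempty Zariski open set. Let $X\subset\C^n$ be a concave toric domain such that
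$$
c_{-K_Z\cdot\beta-1}(X)\le\om(\beta)
$$
for every class $\beta$ of a free rational curve in $Z$. Then $X\st U$.
\end{thm}

Since McDuff--Polterovich \cite{MP} it has been known that K\"ahler forms on a blow up, or equivalently potentials with a logarithmic pole, give embeddings; see \cite{EV,LW,Ev} for ellipsoids. Such potentials are obstructed by curves of every genus, with any number of branches at the pole. We therefore replace the complex structure of $Z\times\C^N$ by one in which the fiber coordinates satisfy $\db w_j=\eta_j$, for $(0,1)$-forms $\eta_j$ on $Z$. This is Gromov's graph construction for the inhomogeneous Cauchy--Riemann equation. A curve in $Z$ lifts for all choices of $\eta_j$ only if it is rational, and then in general only one of its branches can pass through the pole.

By Sullivan's duality \cite{Su}, however, taming forms are obstructed by closed positive currents, and these need not be made of curves. The main step is Proposition \ref{prop:str}: an extremal current that lifts for all $\eta_j$, with Lelong number bounded below, is a rational curve.

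\head{Organization of the paper.}
\S\ref{s:cyc} reduces the construction of embeddings to an inequality for Lelong numbers, and establishes the estimate needed for rational curves. \S\ref{s:main} treats general currents and proves Theorems \ref{thm:proj} and \ref{thm:main} and Corollary \ref{cor:cat}. Theorem \ref{thm:ball} is proved in \S\ref{s:ball}.

\section{Embeddings from positive cycles.}\label{s:cyc}

\subsection{Cycles and twisted products.}

A {\it positive current} on an almost complex manifold with a Riemannian metric is a functional on $2$-forms
$$
T(\alpha)=\int\alpha(v,Jv)\,dm(v),
$$
where $m$ is a finite positive measure on the unit tangent bundle. It is a {\it cycle} if it vanishes on the differentials of compactly supported $1$-forms. We write $S\le T$ if $T-S$ is positive. For a $1$-form $\gamma$ with values in a Hermitian space, the quantity
$$
\|\gamma\|_T^2:=\tfrac12\int\bigl(|\gamma(v)|^2+|\gamma(Jv)|^2\bigr)dm
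$$
depends only on $T$. We normalize $dd^c$ so that $dd^c\log|t|^2$ is the unit mass at $0\in\C$.

On a complex manifold, cycles are the closed positive currents of bidimension $(1,1)$ with finite mass. We use the following standard facts; see \cite[Ch.~III]{D}.

\medskip\noindent{\bf (C1)} Let $W$ be an analytic set. The restriction $1_WT$ of a cycle is a cycle, and a cycle on the complement of $W$ extends by zero to a cycle (Skoda--El Mir). A cycle carried by a submanifold is a current on that submanifold. Points have no mass, and a cycle carried by an irreducible curve is a multiple of it. If a projective modification is an isomorphism off a set of $T$-mass zero, the strict transform $\widehat T$ is a cycle.

\medskip\noindent{\bf (C2)} If $T$ is a cycle on a projective manifold and $W$ is a proper subvariety, there are smooth functions $\chi_j$ with values in $[0,1]$, equal to $1$ near $W$, such that $\chi_j\to1_W$ and $\|d\chi_j\|_T\to0$. Indeed, let $u\le-1$ be quasi-plurisubharmonic with logarithmic poles on $W$. The identity $T(dd^c\log(-u))=0$, applied to smoothings of $u$, shows that $du/u$ is square integrable off $W$. Take for $\chi_j$ a fixed cutoff function of $u/j$.

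\medskip\noindent{\bf (C3)} Let $g$ be a holomorphic section of a Hermitian bundle, defined near its compact zero set $W$, and suppose that $T$ has no mass on $W$. The {\it Lelong number} is
$$
\nu(T,g):=-\int_{\text{off }W}T\wedge dd^c(\chi\log|g|^2)\;\in[0,\infty),
$$
where $\chi$ is a cutoff function equal to $1$ near $W$. If $g$ is a system of coordinates centered at $o$, this is the usual Lelong number $\nu(T,o)$. For a curve it is the sum of the orders of $g$ along the branches. If $g$ pulls back, under a modification as in (C1), to generate the ideal of a divisor $D$, then $\nu(T,g)=\widehat T\cdot D$. Further:

\smallskip\noindent(a) $\nu(T,g)$ is upper semicontinuous among cycles with no mass on $W$.

\smallskip\noindent(b) Let $f$ be a proper holomorphic map with $|g'\circ f|\le C|g|$ near $W$, and suppose that $T$ has no mass on $\{g'\circ f=0\}$. Then $\nu(f_*T,g')\ge\nu(T,g)$.

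\smallskip\noindent Here (a) is Fatou's lemma. Property (b) follows on a common resolution, because a cycle meets nonnegatively any compact effective divisor on which it has no mass.

\medskip
From now until the end of \S\ref{ss:near}, let $Z,U,\om$ be as in Theorem \ref{thm:proj}. Fix $p\in U$ such that every rational curve through $p$ is free; this holds for very general $p$ \cite[II.3.11]{K}. Let $z$ be holomorphic coordinates centered at $p$ on a small ball $V\Subset U$. Denote by $\Hh$ the set of smooth $(0,1)$-forms with compact support in $V\smallsetminus\{p\}$.

For a finite set $I\subset\Hh$ let $M_I:=Z\times\C^I$, with a product metric and fiber coordinates $w_\eta$, $\eta\in I$. Give $M_I$ the almost complex structure $J$ for which the projection to $Z$ is holomorphic and each form $dw_\eta-\eta$ is complex linear. Thus
$$
\db w_\eta=\eta .
$$
The projections $\pr:M_{I'}\to M_I$, $I\subset I'$, are holomorphic. Away from the supports of the $\eta$, and in particular near $o:=(p,0)$, the structure $J$ is the product complex structure.

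\begin{lemma}\label{le:stokes}
Let $T$ be a cycle on $M_I$.

\smallskip\noindent{\rm (i)} If $\alpha$ is a smooth $1$-form with $|\alpha|\le C(1+|w|)$, and $d\alpha(v,Jv)$ has an integrable lower bound, then $T(d\alpha)=0$. In particular, the projections of $T$ are cycles.

\smallskip\noindent{\rm (ii)} $T(i\,dw_\eta\wedge d\bar w_\eta)=0$ and $\|\partial w_\eta\|_T=\|\eta\|_T$. Hence $T$ has mass at most $C_I\,T(\om)$.

\smallskip\noindent{\rm (iii)} If the projection of $T$ to $Z$ has no mass on a subvariety $W$, then $T$ has no mass on $W\times\C^I$.
\end{lemma}

\begin{proof}
Cut $\alpha$ off in the region $r\le|w|\le2r$. The error is bounded by a constant times the mass of $T$ there, which tends to $0$. This proves (i). The form $\frac i2dw_\eta\wedge d\bar w_\eta$ has a primitive of linear growth, and its value on $(v,Jv)$ is $|\partial w_\eta(v)|^2-|\eta(v)|^2$. This proves (ii). Finally, (C2) and the Cauchy--Schwarz inequality show that $1_{W\times\C^I}T$ is a cycle. It vanishes on $\om$, and so is zero by (ii).
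\end{proof}

\subsection{A criterion for embedding.}\label{ss:crit}

Put $N=|I|$, and let $y$ be holomorphic coordinates on $M_I$ centered at $o$. Let $\Xi\subset\Q_+^{n+N}\smallsetminus\{0\}$ be a finite set that meets every coordinate axis, and let $m$ be a common denominator. Define
$$
\phi:=\frac1m\log\sum_{\xi\in\Xi}|y^{m\xi}|^2,\qquad P(\Xi):={\rm conv}(\Xi)+\R_+^{n+N},
$$
and $\nu(T,\phi):=\frac1m\nu\bigl(T,(y^{m\xi})_{\xi\in\Xi}\bigr)$.

We shall use the following local model. Let $\psi$ be a smooth convex function that is constant near $-\infty$ and is the identity on $[t,\infty)$. Then
$$
u_t:=\psi(\phi)+\pi|y|^2
$$
is strictly plurisubharmonic on $\C^{n+N}$. It is a smooth function of the $|y_i|^2$, with partial derivatives $u_{t,i}\ge\pi$. The map $y_i\mapsto y_i\sqrt{u_{t,i}/\pi}$ is proper and pulls $\om_0$ back to $dd^cu_t$. It is therefore a symplectomorphism, equal to the identity near $0$. The moment map becomes
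\begin{equation}\label{eq:mom}
y\;\longmapsto\;\psi'(\phi)\,\xi(y)+\mu(y),\qquad\text{where }\xi(y)\in{\rm conv}(\Xi).
\end{equation}

\begin{prop}\label{prop:dual}
If $\nu(T,\phi)<T(\om)$ for every nonzero cycle $T$ on $M_I$, then $\mu^{-1}\bigl(\R_+^{n+N}\smallsetminus P(\Xi)\bigr)$ embeds into $U\times\C^N$.
\end{prop}

\begin{proof}
For small $\eps>0$ the form $\om_M:=\om+\eps\om_0$ tames $J$ uniformly. Let $k$ be a K\"ahler potential for it near $o$, and let $\chi$ be a cutoff function equal to $1$ near $o$. On $M^\circ:=(U\times\C^I)\smallsetminus\{o\}$ put
$$
\alpha:=\om_M+dd^c\bigl(\chi\,(\phi+\pi|y|^2-k)\bigr).
$$
There are $c>0$ and a compact set $K_0\subset M^\circ$ such that $\alpha(v,Jv)\ge c$ for all unit vectors outside $K_0$.

We claim that $\alpha+d\gamma$ tames $J$ for some $1$-form $\gamma$ with compact support in $M^\circ$. Suppose not, and let $K\supset K_0$ be compact. As $\gamma$ runs over the forms supported in $K$, the functions $(\alpha+d\gamma)(v,Jv)$ on the unit vectors over $K$ form an affine space that misses the open cone of positive functions. By the Hahn--Banach theorem there is a probability measure on these vectors whose current $T_K$ kills all such $d\gamma$ and has $T_K(\alpha)\le0$. The last inequality bounds its mass over $K_0$ from below, independently of $K$. Letting $K$ exhaust $M^\circ$, we obtain a nonzero cycle $T$ on $M^\circ$, and $T(\alpha)\le0$ by Fatou's lemma. Since $J$ is integrable near $M_I\smallsetminus M^\circ$, it extends to a cycle on $M_I$ by (C1). Lemma \ref{le:stokes}(ii) now gives $T(\om)-\nu(T,\phi)=T(\alpha)\le0$, a contradiction.

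Choose a ball $B$ about $o$ on which $\gamma=0$ and $\chi=1$, and take $t$ so negative that $\{\phi\le t\}\subset B$. Replacing $\phi$ by $\psi(\phi)$ turns $\alpha+d\gamma$ into a smooth taming form on $U\times\C^I$ that equals $dd^cu_t$ on $B$. It differs from $\om_M$ by the differential of a compactly supported form. The segment between the two forms consists of taming forms, so they are isomorphic by Moser's argument. Finally, (\ref{eq:mom}) maps $\{\phi\ge t\}$ into $P(\Xi)$. Hence the preimage of the complement of $P(\Xi)$ lies in $B$.
\end{proof}

\subsection{Lifts of rational curves.}

Let $u:\PP^1\to Z$ be simple, that is, birational onto its image, with $u(0)=p$. For $\eta\in\Hh$ let $f_\eta$ be the solution of $\db f_\eta=u^*\eta$ with $f_\eta(0)=0$. Then
$$
u_I:=\bigl(u,(f_\eta)_{\eta\in I}\bigr):\PP^1\to M_I
$$
is holomorphic and $u_I(0)=o$. By Cauchy's formula, each of the numbers $f_\eta'(0)$ and $f_\eta(t)$, where $t\in u^{-1}(p)\smallsetminus\{0\}$, is the integral of $u^*\eta$ against a nonzero meromorphic $1$-form. Since $u$ is simple, $u^*\eta$ can be any $(0,1)$-form supported in a suitable small disc. Therefore
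\begin{equation}\label{eq:nonz}
\text{none of the functionals }\ \eta\mapsto f_\eta'(0),\ \ \eta\mapsto f_\eta(t)\ \text{ is zero.}
\end{equation}
This remains true if we only use forms supported in a fixed spherical shell about $p$. So the lifts can be made immersed at $0$ even when $u$ has a cusp there. This gives the following transversality statement.

\begin{lemma}\label{le:gen}
Given $R>0$, there are a finite set $I_0\subset\Hh$ and a polynomial map $G:\C^{I_0}\to\C^n$ with $G(0)=0$ that have the following property. Let $u$ be as above, of class $\beta$ with $\om(\beta)\le R$, and let $v_i$ be the order at $0$ of $(z_i+G_i(w))\circ u_{I_0}$. Then
$$
\textstyle\sum_{i=1}^n(v_i-1)\le-K_Z\cdot\beta-2 .
$$
\end{lemma}

\begin{proof}
Only finitely many classes $\beta$ occur. Since the maps $u$ are free, those in class $\beta$ form a manifold $\mathcal M_\beta$ of complex dimension $e:=-K_Z\cdot\beta$. The $2$-dimensional complex group ${\rm Aut}(\PP^1,0)$ acts on it freely. The number $f_\eta'(0)$ is smooth in $u$, and is linear and surjective in $\eta$ by (\ref{eq:nonz}). By parametric transversality, a generic set $I_0$ of more than $\max e$ forms has $(f_\eta'(0))_{\eta\in I_0}\ne0$ on every $\mathcal M_\beta$.

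Now fix $q\in\Z^n_{>0}$ with $\sum(q_i-1)=e-1$. The conditions $v_i\ge q_i$ are $e-1$ smooth complex valued equations on $(u,G)$. Some $f_\eta$ is a local coordinate at $0$, so the equations are submersive in $G$ once its degree is large. For generic $G$ their solution set in $\mathcal M_\beta$ is thus a manifold of real dimension $2$. It is invariant under ${\rm Aut}(\PP^1,0)$, and hence is empty. Take $G$ generic for all the finitely many pairs $(\beta,q)$.
\end{proof}

\section{Embedding concave domains.}\label{s:main}

We first show that if Proposition \ref{prop:dual} applies for no $I$, then the offending cycles can be chosen coherently. We then identify them with the lifts of one rational curve. The theorems are proved in \S\ref{ss:proofs}.

\subsection{Systems of cycles.}

\begin{defn}\rm
A {\it system} is a family $T=(T_I)$ of cycles on the $M_I$, one for each finite $I\subset\Hh$, such that $\pr_*T_{I'}\le T_I$ whenever $I\subset I'$. It is {\it exact} if equality always holds. It is {\it extremal} if, whenever it is a sum of two systems, both are multiples of it.
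\end{defn}

Fix a positive integer $R$, and take $I_0,G$ from Lemma \ref{le:gen}. Fix also a finite set $\Xi_0\subset\Q^n_+\smallsetminus\{0\}$ that meets every axis. For $I\supset I_0$ we use the coordinates $(z+G(w),w)$ at $o$ and the function
\begin{equation}\label{eq:phi}
\phi_I:=\frac1m\log\Bigl(\sum_{\xi\in\Xi_0}\bigl|(z+G(w))^{m\xi}\bigr|^2+\sum_{\eta\in I}|w_\eta|^{2mR}\Bigr).
\end{equation}

\begin{lemma}\label{le:sys}
Suppose that for every $I\supset I_0$ some nonzero cycle $S$ on $M_I$ has $\nu(S,\phi_I)\ge S(\om)$. Then there is an exact extremal system $T$ with $T_\emptyset(\om)=1$ and $\nu(T_I,\phi_I)\ge1$ for all $I\supset I_0$. Moreover, there is $\nu_0>0$ such that $\nu(T_I,o)\ge\nu_0$ for all $I$.
\end{lemma}

\begin{proof}
If $I_0\subset I\subset I'$ and $S$ is a cycle on $M_{I'}$, then
\begin{equation}\label{eq:proj}
\nu(\pr_*S,\phi_I)\ge\nu(S,\phi_{I'}).
\end{equation}
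To see this, compactify the fibers of $\pr$ near $o$ to projective spaces, extend $S$ by (C1), and apply (C3b). The hypothesis on mass holds by Lemma \ref{le:stokes}(iii) with $W=\{p\}$. In the same way, projection does not decrease ordinary Lelong numbers at $o$.

Let $\mathcal K$ be the convex set of systems with $T_\emptyset(\om)\le1$, with the product of the weak topologies. The condition $\pr_*T_{I'}\le T_I$ is closed, since it says that $\pr_*(\zeta T_{I'})\le T_I$ for all compactly supported continuous $0\le\zeta\le1$. Hence $\mathcal K$ is compact, by Lemma \ref{le:stokes}(ii) and Tychonoff's theorem. The function
$$
\nu(T):=\inf_{I\supset I_0}\nu(T_I,\phi_I)
$$
is upper semicontinuous. By (\ref{eq:proj}) it is a decreasing limit of linear functions, and so is affine.

Normalize the given cycle on $M_I$ by $S(\om)=1$. Its projections, together with the zero cycle at all indices not contained in $I$, form an element of $\mathcal K$. A cluster point of these elements, as $I$ increases, has $\nu\ge1$. By Bauer's maximum principle there is an extreme point $T$ of $\mathcal K$ with $\nu(T)\ge1$. It is an extremal system, and $T_\emptyset(\om)=1$.

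As $I'$ increases, the cycles $\pr_*T_{I'}$ on $M_I$ decrease, and so converge in mass to a cycle $T'_I$. Then $T'$ is an exact system and $T-T'$ is a system. Also $\nu(T')\ge1$ by (\ref{eq:proj}) and (C3a). Thus $T'$ is a nonzero multiple of $T$, and $T$ is exact.

Finally, $\phi_I\ge L\log(|z|^2+|w|^2)-C_I$ near $o$, with $L$ independent of $I$. By (C3b) we may take $\nu_0=1/L$.
\end{proof}

\begin{prop}\label{prop:str}
Let $T$ be an exact extremal system with $\nu(T_I,o)\ge\nu_0>0$ for all $I$. Then there are $c>0$ and a simple map $u:\PP^1\to Z$ with $u(0)=p$ such that $T_I=c\,[u_I(\PP^1)]$ for all $I$.
\end{prop}

\subsection{Proof of Proposition \ref{prop:str}.}\label{ss:near}

Let $\widehat Z\to Z$ be a composite of finitely many (possibly no) blow ups of points over $p$, and let $F$ be the preimage of $p$. We denote the strict transforms of $T_\emptyset$ and $T_I$ by $\widehat T$ and $\widehat T_I$. They are cycles on $\widehat Z$ and $\widehat Z\times\C^I$ with no mass over $F$, and Lemma \ref{le:stokes} holds for them with the same proof. Extremality enters through the fact that functions of small energy behave like constants.

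\begin{lemma}\label{le:erg}
Let $\alpha$ be a smooth $2$-form on $\widehat Z$ with $\widehat T(\alpha)=0$, and let $\delta>0$. There is $\delta'>0$ such that, for every $I$ and every smooth $f:\widehat Z\times\C^I\to[0,1]$,
$$
\|df\|_{\widehat T_I}<\delta'\quad\Longrightarrow\quad|\widehat T_I(f\alpha)|\le\delta .
$$
\end{lemma}

\begin{proof}
Otherwise there are $I_j,f_j$ with $\|df_j\|\to0$ and $|\widehat T_{I_j}(f_j\alpha)|>\delta$. Let $(S_I)$ be a cluster point of the families $\bigl(\pr_*(f_j\widehat T_{I\cup I_j})\bigr)_I$. Each $S_I$ is closed, by Lemma \ref{le:stokes}(i) and the Cauchy--Schwarz inequality. The same applies to $1-f_j$. Thus $S$ and $\widehat T-S$ are the strict transforms of two systems with sum $T$. Hence $S_\emptyset$ is a multiple of $\widehat T$, which contradicts $|S_\emptyset(\alpha)|\ge\delta$.
\end{proof}

The next lemma is the heart of the proof. It says that no sequence of blow ups can disperse the Lelong number.

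\begin{lemma}\label{le:key}
There is a point $x\in F$ with $\nu(\widehat T,x)\ge\nu_0$.
\end{lemma}

The idea is to use the fiber coordinates to solve a Mittag-Leffler problem along $\widehat T$. We find functions that have the same poles as the affine coordinates of $\widehat Z$ near $F$, and no other poles. They have small degree, and so are almost constant. On the other hand they agree with those coordinates where the cycle passes through $o$.

\begin{proof}
Embed $\widehat Z$ in some $\PP^r$, in no hyperplane. Write the homogeneous coordinates as $(\ell,\sigma)$, where $\sigma=(\sigma_1,\dots,\sigma_r)$. They are sections of $L=\mathcal O(1)$, which we give the metric with $|\ell|^2+|\sigma|^2=1$. Let $\theta$ be its curvature form, and for $\ka>0$ put $\theta_\ka:=\theta+dd^c\log(|\ell|^2+\ka)\ge0$.

The average of $\log|\ell|^2$ over all unitary changes of coordinates is constant. So for almost every choice, $\log|\ell|$ is integrable with respect to the mass of $\widehat T$. The measures $\widehat T\wedge\theta_\ka$ then converge, as $\ka\to0$, to a positive measure $m_\ell$. The average of the $m_\ell$ is $\widehat T\wedge\theta$, so we may also assume that $m_\ell(F)=0$.

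Fix $\eps>0$. Choose a smooth $\rho:\widehat Z\to[0,1]$ that vanishes near $F$ and satisfies $\int(1-\rho)\,dm_\ell<\eps$. Choose a cutoff function $\chi$, equal to $1$ near $F$, whose support lies over $V$ and misses that of $\rho$.

\head{Step 1:} {\it Almost holomorphic sections.}
For small $\tau>0$ let $c_\tau:\widehat Z\to[0,1]$ be a smooth function that vanishes near $\{\ell=0\}$ and equals $1$ where $|\ell|\ge\tau$. The $r$ forms $c_\tau(\sigma_i/\ell)\db\chi$ belong to $\Hh$. Let $T^\tau$ be the corresponding cycle $\widehat T_I$ on $\widehat Z\times\C^r$. The section
$$
s:=\chi\sigma-\ell w
$$
of $L^{\oplus r}$ satisfies $\db s=(1-c_\tau)\sigma\,\db\chi$. Since $\widehat T$ has no mass on $\{\ell=0\}$, we have $\|\db s\|_{T^\tau}\to0$ as $\tau\to0$.

Let $Y$ be the closure of the total space of $L^{\oplus r}$ in $\widehat Z\times\PP^{2r}$ under $(x,s)\mapsto(x,[\ell:\sigma:s])$. It is a $\PP^r$-bundle over $\widehat Z$. The forms
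$$
\Theta_\ka:=\theta+dd^c\log(|\ell|^2+|s|^2+\ka),\qquad\ka>0,
$$
are pullbacks of Fubini--Study forms on $\PP^{2r}$. So they are smooth, semipositive and cohomologous on $Y$, and $\theta+\Theta_1$ is K\"ahler.

The map $\Phi=(x,s):\widehat Z\times\C^r\to Y$ has $|d\Phi|\le C(1+|w|)$ and $\|\db\Phi\|_{T^\tau}\to0$. On complex lines $\Phi^*\Theta_\ka\ge-C_\ka|\db\Phi|^2$, so Lemma \ref{le:stokes}(i) gives
\begin{equation}\label{eq:deg}
T^\tau(\Phi^*\Theta_\ka)=\widehat T(\theta).
\end{equation}
Hence $\|d\Phi\|_{T^\tau}$ is bounded, and the currents $S^\tau:=\Phi_*T^\tau$ have bounded mass. They are closed, again by Lemma \ref{le:stokes}(i). Along a sequence $\tau\to0$ they converge to a closed current $S$, which is positive because $\|\db\Phi\|_{T^\tau}\to0$. Thus $S$ is a cycle on $Y$ that projects to $\widehat T$.

\head{Step 2:} {\it The map $h=[\ell:s]$ has small degree.}
This map $Y\smallsetminus A\to\PP^r$ is holomorphic, where $A=\{\ell=0,\,s=0\}$. It pulls the Fubini--Study form back to $\Theta_0:=\lim_{\ka\to0}\Theta_\ka$. Near the support of $\rho$ the complex structure is the product one and $s=-\ell w$. There we have
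$$
\Phi^*\Theta_\ka=\theta_\ka+\varpi-dd^cq,\qquad \varpi:=dd^c\log(1+|w|^2),
$$
where
$$
0\;\le\; q:=\log\frac{|\ell|^2+\ka}{|\ell|^2+\ka/(1+|w|^2)}\;\le\;\log\Bigl(1+\frac\ka{|\ell|^2}\Bigr).
$$
Lemma \ref{le:stokes}(i), applied to $\rho\,d^cq-q\,d^c\rho$, gives $T^\tau(\rho\,dd^cq)=T^\tau(q\,dd^c\rho)$. Since $\log|\ell|$ is integrable, this tends to $0$ with $\ka$, uniformly in $\tau$. By (\ref{eq:deg}),
$$
T^\tau(\rho\varpi)+S^\tau\bigl((1-\rho)\Theta_\ka\bigr)=\widehat T\bigl((1-\rho)\theta_\ka\bigr)+T^\tau(q\,dd^c\rho)<\eps
$$
for all small $\ka$ and all $\tau$. We have $\rho\varpi=\rho\,\Phi^*\Theta_0$ off $\Phi^{-1}(A)$. Letting $\tau\to0$ therefore gives
$$
\int_{Y\smallsetminus A}S\wedge\rho\,\Theta_0+S\bigl((1-\rho)\Theta_\ka\bigr)\le\eps .
$$
Let $S'$ be the part of $S$ that lies over $F$. It is a cycle, so $S'(\Theta_\ka)$ does not depend on $\ka$. Letting $\ka\to0$, we conclude that
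\begin{equation}\label{eq:small}
\int_{Y\smallsetminus A}S\wedge\Theta_0\le\eps,\qquad S'(\Theta_1)\le\eps .
\end{equation}

\head{Step 3:} {\it Contact with the diagonal.}
Let $g:=(z,s-\sigma)$, with zero set $B=\{x\in F,\ s=\sigma(x)\}$. The sets $A$ and $B$ are disjoint. Each is contained in a section of $Y$ and lies over a set of $\widehat T$-mass zero. By (C1), neither carries mass for $S$.

Over the interior of $\{\chi=1\}$ the map $\Phi$ is holomorphic and $s-\sigma=-\ell w$. Hence $S^\tau$ is positive there, and $|g\circ\Phi|\le C|(z,w)|$. Compactify $\C^r$ to $\PP^r$ and resolve $\Phi$ by a modification over the hyperplane at infinity. Then (C3b) gives $\nu(S^\tau,g)\ge\nu_0$, and so $\nu(S,g)\ge\nu_0$ by (C3a).

The form $\Theta_1+dd^c\log\bigl(|s-\sigma|^2/(|\ell|^2+|s|^2+1)\bigr)$ is semipositive off $\{s=\sigma\}$. Therefore
$$
\nu(S',g)\le\nu(S',s-\sigma)\le S'(\Theta_1)\le\eps .
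$$
Let $Q_\eps$ be the push forward of $S-S'$ by $(x,h)$, taken after resolving $h$ by a modification over $A$. It is a cycle on $\widehat Z\times\PP^r$ that projects to $\widehat T$. By (\ref{eq:small}) its degree over $\PP^r$ is at most $\eps$. The section $g':=(z,x\wedge h)$ vanishes exactly on $\{(x,x):x\in F\}$. Since $h=x$ where $s=\sigma$, the pullback of $g'$ is $O(|g|)$ near $B$. As $S-S'$ has no mass over $F$, (C3b) yields
\begin{equation}\label{eq:cont}
\nu(Q_\eps,g')\ge\nu_0-\eps .
\end{equation}

\head{Step 4:} {\it Passage to the limit.}
Along a sequence $\eps\to0$ the $Q_\eps$ converge to a cycle $Q$ of degree zero over $\PP^r$. Thus $Q$ is tangent to the slices $\widehat Z\times\{b\}$.

Take $\alpha,\delta,\delta'$ as in Lemma \ref{le:erg}. For a smooth $f:Y\to[0,1]$ we have $\|d(f\circ\Phi)\|_{T^\tau}\to\|df\|_S$, because $\|d\Phi\|_{T^\tau}$ is bounded and $\|\db\Phi\|_{T^\tau}\to0$. So $\|df\|_S<\delta'$ implies $|S(f\alpha)|\le\delta$. Apply this to $f=(1-\chi_j)\,k(h)$, where $k:\PP^r\to[0,1]$ is smooth and the $\chi_j$ are given by (C2) for $S$ and $A$. By (\ref{eq:small}),
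$$
\limsup_{j\to\infty}\|df\|_S\le C_k\sqrt\eps .
$$
The cycle $S'$ is tangent to the fibers of $Y$, and so vanishes on $f\alpha$. Hence $|Q_\eps(k(h)\alpha)|\le\delta$ for small $\eps$.

It follows that $Q(k(h)\alpha)=0$ whenever $\widehat T(\alpha)=0$. Therefore
$$
Q=\int_{\PP^r}\bigl(\widehat T\times\{b\}\bigr)\,dP(b)
$$
for a probability measure $P$. In particular $Q$ has no mass over $F$, so $\nu(Q,g')\ge\nu_0$ by (\ref{eq:cont}) and (C3a). But $\nu(Q,g')=\int_F\nu(\widehat T,b)\,dP(b)$. The lemma follows.
\end{proof}

We can now identify the system.

\head{Claim 1:} {\it $T_\emptyset$ is a multiple of an irreducible curve $C$.}

\begin{proof}
Let $W\subset Z$ be a proper subvariety. Lemma \ref{le:erg}, applied to the functions in (C2), shows that $1_WT_\emptyset$ is a multiple of $T_\emptyset$. So $W$ carries either all or none of the mass. Let $C$ be the smallest subvariety of $Z$ that carries $T_\emptyset$. It is irreducible and has positive dimension.

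By Lemma \ref{le:key} we may blow up $k$ times in succession, each time at a point where the strict transform has Lelong number at least $\nu_0$. Let $D_1,\dots,D_k$ be the total transforms of the exceptional divisors. Then $\widehat T\cdot D_i\ge\nu_0$.

Let $H$ be very ample on $Z$. The sections of $jH$ whose pullbacks vanish on the divisor $D_1+\dots+D_k$ form a subspace of codimension at most $k$, since each blow up imposes at most one condition. If such a section does not vanish on $C$, its zero set has no mass, and so
$$
0\le\widehat T\cdot\bigl(jH-\textstyle\sum D_i\bigr)\le j\,T_\emptyset\cdot H-k\nu_0 .
$$
Take the least $k$ for which the right side is negative. Then the restriction of $H^0(Z,jH)$ to $C$ has dimension at most $k=O(j)$. Hence $\dim C=1$, and $T_\emptyset=c\,[C]$ by (C1).
\end{proof}

\head{Claim 2:} {\it $C$ is rational, and $T$ consists of its lifts.}

\begin{proof}
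Let $u:\widetilde C\to C$ be the normalization. By Lemma \ref{le:stokes}(iii), $T_I$ has no mass over the singular points of $C$. It is carried by $C\times\C^I$: by (C2) its restriction to the complement is a cycle, and this is zero by Lemma \ref{le:stokes}(ii). So $T_I$ defines a positive current on $\widetilde C\times\C^I$. This current is closed by (C2), and satisfies Lemma \ref{le:stokes}(i).

Let $\gamma$ be a holomorphic $1$-form on $\widetilde C$. On complex lines $d(w_\eta\gamma)=u^*\eta\wedge\gamma$. Hence $\int u^*\eta\wedge\gamma=0$ for all $\eta\in\Hh$, and so $\gamma=0$. Thus $\widetilde C=\PP^1$.

Solve $\db f_\eta=u^*\eta$. The function $h_\eta=w_\eta-f_\eta$ is holomorphic and $T_I(i\,dh_\eta\wedge d\bar h_\eta)=0$, so $\|dh_\eta\|_{T_I}=0$. Consequently, for smooth $k:\C\to[0,1]$, multiplication by $k(h_\eta)$ and by $1-k(h_\eta)$ splits $T$ into two systems. By extremality $h_\eta$ is constant almost everywhere, and we absorb the constant in $f_\eta$. Then $T_I$ is $c$ times the image of $(u,(f_\eta)_{\eta\in I})$.

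Every one of these curves passes through $o$. Since $u^{-1}(p)$ is finite, it contains a point at which all the $f_\eta$ vanish. Call that point $0$.
\end{proof}

This completes the proof of Proposition \ref{prop:str}.

\subsection{Proof of Theorems \ref{thm:proj} and \ref{thm:main}.}\label{ss:proofs}

\head{Proof of Theorem \ref{thm:proj}.}
We must embed $\la X\times B^{2N}(R_0)$, for given $\la<1$ and $R_0>0$. Choose $\la<\la_1<\la_2<1$, and an integer $R$ with $(1-R_0/R)\la_1>\la$. We have $P_X+\R^n_+=P_X$, and $P_X$ has bounded complement. So we can choose the finite rational set $\Xi_0$ with
$$
\la_2P_X\subset P(\Xi_0)\subset\la_1P_X .
$$
Define $\phi_I$ by (\ref{eq:phi}). If $(\xi,\xi')\in\R^n_+\times\R^N_+$ lies in the polyhedron of $\phi_I$ and $\sum\xi'_j\le R_0$, then $\xi\in(1-R_0/R)P(\Xi_0)$. Hence the domain in Proposition \ref{prop:dual} contains $\la X\times B^{2N}(R_0)$. It suffices to show that the hypothesis of that proposition holds for some $I\supset I_0$.

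If it does not, Lemma \ref{le:sys} and Proposition \ref{prop:str} give a simple rational curve $u$ through $p$, of class $\beta$ say, such that
$$
\om(\beta)\le\nu\bigl([u_I(\PP^1)],\phi_I\bigr)\qquad\text{for all }I\supset I_0 .
$$
By (\ref{eq:nonz}) we can choose $I$ so that $u_I^{-1}(o)=\{0\}$ and some $f_\eta'(0)\ne0$. Let $v_i$ be the order of $(z_i+G_i(w))\circ u_I$ at $0$. The inequality becomes
$$
\om(\beta)\le\min\Bigl\{R,\ \min_{\xi\in\Xi_0}\langle v,\xi\rangle\Bigr\}.
$$
In particular Lemma \ref{le:gen} applies, and $\sum(v_i-1)\le-K_Z\cdot\beta-2$. Since $u$ is free, (\ref{eq:cave}) and our hypothesis give
$$
\om(\beta)\le\la_2\min_{\xi\in P_X}\langle v,\xi\rangle\le\la_2\,c_{-K_Z\cdot\beta-1}(X)\le\la_2\,\om(\beta).
$$
This is absurd. \qed

\head{Proof of Theorem \ref{thm:main}.}
(i) The product $\la X\times B^{2N}(R)$ contains the concave toric domain whose convex set is generated by $\la P_X\times\{0\}$ and the points $(0,Re_j)$. Extending $v$ by ones in (\ref{eq:cave}), we see that this domain has $c_k\ge\min\{\la c_k(X),R\}$. Its image lies in the product of $X'$ with a large polydisc. Extending $v$ by zeros in (\ref{eq:vex}), we see that this product has $c_k\le c_k(X')$. Now take $R$ large and $\la$ near $1$.

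\smallskip
(iii) Let $\Omega'=\mu(X')$ and $\la<1$. There is a Delzant polytope $\Pi$ with $\la\Omega'\subset\Pi\subset\Omega'$: approximate $\Omega'$ by a rational polytope and resolve it by small cuts. Besides those in the coordinate hyperplanes, $\Pi$ has facets $\langle v_j,\xi\rangle=h_j>0$, with primitive outward conormals $v_j$. Let $Z$ be its toric manifold, let $D_j$ be the divisors of these other facets, and put $U=Z\smallsetminus\bigcup D_j$. Then $U$ is symplectomorphic to an open subset of $X'$.

Let $k_j\ge1$ be the sum of the positive entries of $v_j$. Since $\la\Omega'\subset\Pi$, formula (\ref{eq:vex}) gives $h_j\ge\la c_{k_j}(X')$. If $\beta$ is the class of a free curve, the integers $m_j=\beta\cdot D_j$ are nonnegative. The linear relations among the toric divisors show that $\beta$ meets the $i$th coordinate divisor $\sum_jm_jv_{j,i}$ times. Therefore
$$
-K_Z\cdot\beta\le\sum m_j(k_j+1),\qquad\om(\beta)=\sum m_jh_j\ge\la\sum m_j\,c_{k_j}(X').
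$$
Apply (\ref{eq:crit}) to the list in which $k_j$ occurs $m_j$ times. It gives $c_{-K_Z\cdot\beta-1}(\la X)\le\om(\beta)$. By Theorem \ref{thm:proj}, $\la X\st X'$ for all $\la<1$, as required.

\smallskip
(ii) For an ellipsoid $E$ with axes $a_i$ put
$$
\Lambda_E(t):=\#\{k:c_k(E)\le t\}=\textstyle\sum_i\lfloor t/a_i\rfloor .
$$
This function is superadditive, so $c_{k+l}(E)\le c_k(E)+c_l(E)$. The same then holds for every concave $X$. For if $v$ attains the value $A=c_{k+l}(X)$ in (\ref{eq:cave}), then $X$ contains $E=E(A/v_1,\dots,A/v_n)$, and $c_{k+l}(E)\ge A$. Thus the left side of (\ref{eq:crit}) is at most $\sum_l c_{k_l+1}(X)$, and (ii) follows from (iii). \qed

\head{Proof of Corollary \ref{cor:cat}.}
We have $\Lambda_{E\oplus F}=\Lambda_E+\Lambda_F$, so the ``if'' part follows from Theorem \ref{thm:main}(i).

Conversely, suppose that $\Lambda_E\ge\Lambda_{E'}$ and $\la<1$. Then $\Lambda_{\la E}\ge\Lambda_{E'}$, with strict inequality for all $t$ at least some $t_0$. Let $b$ be the shortest axis of $E'$, and choose an integer $K$ with $Kb>t_0$. Let $F$ have the axes $b,2b,\dots,Kb$, each repeated $2K$ times. To verify (\ref{eq:crit}) it suffices to show that for all $t_1,\dots,t_s\ge b$,
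$$
\Lambda_{\la E\oplus F}\bigl(\textstyle\sum t_l\bigr)-\sum\Lambda_{E'\oplus F}(t_l)\;\ge\; s-1 .
$$
By superadditivity, each $t_l\ge t_0$ contributes at least $1$ to the left side. So we may assume that the number $s'$ of the remaining $t_l$ is at least $2$. Let $t$ be their sum, and let $a\le Kb$ be the least multiple of $b$ that exceeds each of them. Then $t\ge a$ and $t\ge s'b$, so $\lfloor t/a\rfloor\ge s'/2K$, whereas $\lfloor t_l/a\rfloor=0$ for each of them. The $2K$ axes equal to $a$ therefore contribute at least $s'$ more. \qed

\section{Embedding ellipsoids into a ball.}\label{s:ball}

The upper bound in Theorem \ref{thm:ball} follows from (\ref{eq:ball}) and the inclusion $E\subset B^{2n}(a)$. For the lower bound we count spheres with the local tangency constraints of Cieliebak--Mohnke \cite{CM} and McDuff--Siegel \cite{MS1}.

\subsection{The obstructions.}

\begin{prop}\label{prop:obs}
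Let $k_1\ge2$ and $k_2,\dots,k_n\ge0$ be integers with sum $n$. Let $d\ge2$, and assume that $d=2$ or $k_1=n$. Put
$$
q_1=(k_1+1)d-1,\qquad q_i=k_id+1\quad(i\ge2).
$$
If $E(a_1,\dots,a_n)\st B^{2n}(1)$, then $\min_ia_iq_i\le d$.
\end{prop}

\begin{proof}
Fix $\la<1$. For some $N$ the ellipsoid $E(\la a_1,\dots,\la a_n,3d,\dots,3d)$ embeds in $M=\PP^n\times T^{2N}$, where lines have area $1$ and $T^{2N}$ is a large flat torus. Let $J_0$ be the product complex structure. We shall choose holomorphic coordinates $y=(z,w)$ centered at a point $o\in M$, and consider tame structures $J$ that equal $J_0$ near $o$. Call a $J$-holomorphic sphere $u$ of degree $1\le e\le d$ {\it heavy} if
$$
u(0)=o,\qquad\ord_0(z_i\circ u)\ge eq_i/d\quad\text{for all }i .
$$
If a multiple cover is heavy, so is the underlying simple sphere. Put $r=k_1+1\ge3$. For $e<d$ the conditions read $\ord z_1\ge re$ and $\ord z_i\ge k_ie+1$ for $i\ge2$. Spheres of degree $e$ through $o$ depend on $(n+1)e-2$ complex parameters. So heavy spheres have expected real dimension $-2$ when $e<d$, and $0$ when $e=d$.

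\head{Step 1:} {\it For suitable $z$ there is a heavy $J_0$-sphere, and all of them have degree $d$ and are regular.}
Let $Y\subset\PP^n$ be a smooth complete intersection of hypersurfaces of the degrees $k_i>0$, $i\ge2$. Some $k_i$ vanishes, so $\dim Y\ge2$. Also $-K_Y=\mathcal O(r)$. We take the equations of these hypersurfaces as the corresponding coordinates $z_i$. By B\'ezout's theorem every heavy $J_0$-sphere then lies in $Y$. It remains to choose the base point $p\in Y$ and the germ $\Sigma=\{z_1=0\}\subset Y$.

There is a free, simple, immersed sphere $u_0$ of degree $d$ in $Y$. This is clear if $k_1=n$, since then $Y=\PP^n$. If $d=2$, recall that $Y$ is covered by lines \cite[V.4]{K}, and deform a double cover of a free line. The nearby maps form a manifold of dimension $2r+\dim Y$, in which the double covers have dimension $r+\dim Y+2$. So the general one is a smooth conic.

The normal bundle of $u_0$ is $\bigoplus\mathcal O(b_j)$, with $b_j\ge0$ and $\sum b_j=rd-2$. Choose a function $z_1$ that vanishes on the branch of $u_0$ at $0$ and whose differential along it is the conormal vector $(e^t,e^{2t},\dots)$. A nonzero normal field $\xi$ that vanishes at $0$ then has
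$$
dz_1(\xi)=t\sum P_j(t)e^{jt},\qquad\deg P_j<b_j .
$$
The sum is a nonzero solution of a constant coefficient linear differential equation of order $rd-2$. Hence $\ord_0dz_1(\xi)\le rd-2<q_1$. Thus $u_0$ is a transverse solution of our constraints in $Y$, and it persists when $p$ and $\Sigma$ are perturbed.

Complete $z_1$ to coordinates $(z_1,z')$ on $Y$, and replace $z_1$ by $z_1-g(z')$, for a small generic polynomial $g$ of large degree $D$. To contain a given branch of a curve imposes at least $D+1$ conditions on $g$. So for large $D$, the germ $\Sigma$ contains no branch of a rational curve of degree at most $d$. For each $e\le d$ and $c\ge1$, consider the simple spheres of degree $e$ in $Y$ with $\ord_0(z_1\circ u)=c$. They form a countable union of manifolds. Choose $p\in\Sigma$, close to $u_0(0)$, to be a regular value of $u\mapsto u(0)$ on all of these.

Let $u$ be such a sphere with $u(0)=p$. Let $\mathcal V\subset u^*TY$ be the sheaf of fields with $dz_1(\xi)=O(t^c)$. It has degree $re-c$. By the choice of $p$ it has sections whose values at $0$ span $T_p\Sigma$. Together with $du(t\partial_t)$, they span the fiber of $\mathcal V$ at $0$. So $\mathcal V$ is a sum of line bundles of nonnegative degree. Its degree is positive, because $du(t\partial_t)$ vanishes at $\infty$. Thus $c\le re-1$, and there are no heavy spheres of degree $e<d$.

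If $u$ is heavy of degree $d$, it is therefore simple and $c=q_1$. Its deformation sheaf in $Y$ contains $\mathcal V(-1)$ with torsion quotient, and so has $H^1=0$. Each direction normal to $Y$ in $M$ adds a quotient $\mathcal O(-1)$. Hence $u$ is regular in $M$.

\head{Step 2:} {\it There is a heavy sphere for every $J$.}
As in \cite{MP}, after rescaling $y$ we may replace the form on $M$ by a cohomologous K\"ahler form that equals $dd^c\pi|y|^2$ near $o$. By Moser's theorem this does not change the symplectic manifold.

Suppose that $J_1$ has no heavy spheres. Join it to $J_0$ by a generic path $J_t$ of tame structures that are fixed near $o$. Evaluation of jets at $0$ is a submersion on the universal moduli space of simple spheres \cite[\S6]{CM}. Hence no $J_t$ has a heavy sphere of degree less than $d$, and those of degree $d$ form an oriented $1$-manifold.

This manifold is compact, by the argument for the ``hidden constraints'' of \cite{MS1}, which runs as follows. Let $\phi$ be as in \S\ref{ss:crit}, with exponent $d/q_i$ on $z_i$ and exponent $d$ on each $w_j$. A sphere of degree $e\le d$ is heavy exactly when its marked branch has $\nu(\cdot,\phi)\ge e$. Consider a Gromov limit of heavy spheres of degree $d$, and suppose that its marked point lies on a maximal tree of constant components. The adjacent nonconstant components $u_1,\dots,u_s$ are distinct, because the genus is zero. The part of the approximating spheres that is bounded by small circles about the attaching points converges near $o$, as a current, to the sum of the corresponding branches of the $u_l$. By (C3a), the numbers $\nu(\cdot,\phi)$ of these branches add up to at least $d\ge\sum\deg u_l$. So some $u_l$ is heavy. If instead the marked point lies on a nonconstant component, that component is heavy. In either case the heavy component has degree $d$, and by stability it is the whole limit.

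The boundary of this compact $1$-manifold consists of the heavy $J_0$-spheres. There is at least one, and all count positively since $J_0$ is integrable. This is a contradiction.

\head{Step 3:} {\it Completion of the proof.}
Choose rational numbers $0<a_i'<\la a_i$. Now let $\phi$ have exponent $a_i'$ on $z_i$ and exponent $2d$ on each $w_j$. For very negative $t$, (\ref{eq:mom}) shows that $W=(\{\phi\le t+1\},dd^cu_t)$ embeds in our ellipsoid, and hence in $M$. After a Hamiltonian isotopy of $M$, the embedding agrees with the chart $y$ near the origin. Choose $J$ to extend the complex structure of $W$, and let $u$ be a heavy sphere, of degree $e$. By Stokes' theorem,
$$
e\;\ge\int_{u^{-1}(W)}u^*dd^c\psi(\phi)\;\ge\;\nu([u(\PP^1)],\phi)\;\ge\;\min\Bigl\{2d,\ \frac ed\min_ia_i'q_i\Bigr\},
$$
where the image is counted with multiplicity. Thus $\min a_i'q_i\le d$. Now let $a_i'\to\la a_i$ and $\la\to1$.
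\end{proof}

\subsection{Proof of Theorem \ref{thm:ball}.}

After rescaling, we must show that $E$ does not stably embed into $B^{2n}(1)$ if $a>1$ and $c_{(n+1)d-1}(E)>d$ for some $d$. Write $1/a_i=k_i+s_i$, with $k_i\in\Z$ and $0\le s_i<1$. By Theorem \ref{thm:main}(i) we may assume that $c_n(E)\le1$, that is, $\sum k_i\ge n$. Since $\Lambda_E(d)\le(n+1)d-2$, we then have $\sum k_i=n$. Since $a>1$, some $k_i$ is zero, and hence some $k_i\ge2$.

Put $f(e):=\sum\lfloor es_i\rfloor=\Lambda_E(e)-ne$, and let $d\ge2$ be the least integer with $f(d)\le d-2$.

If $d=2$, then all $s_i<\frac12$. Order the axes so that $k_1\ge2$. Then $a_i(2k_i+1)>2$ for all $i$, and Proposition \ref{prop:obs} rules out the embedding.

If $d>2$, then some $s_i$, say $s_1$, is at least $\frac12$. No other one is, for otherwise $f(e)\ge e-1$ for all $e$. As there are at most two distinct axes, $a_2=\dots=a_n$. Now $k_1+(n-1)k_2=n$, one of $k_1,k_2$ is zero, and $n\ge3$. Hence $k_1=n$ and $k_2=0$.

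We claim that $ds_2<1$. If not, let $e\le d$ be the least integer with $es_2\ge1$. Then $\lfloor(e-1)s_1\rfloor=f(e-1)\ge e-2$, and so $f(e)\ge(e-2)+(n-1)\ge e$. This gives $f(d)\ge f(e)+f(d-e)\ge d-1$, which is false. Thus $ds_i<1$ for $i\ge2$, and $ds_1<d-1$. In other words $a_iq_i>d$ for all $i$, and Proposition \ref{prop:obs} again rules out the embedding. This proves the first formula.

Finally let $E=E(1,a,\dots,a)$, and apply this argument to $\frac1AE$ with $A<c^{st}(E)$. Then $A<a$, so $k_2=\dots=k_n=0$. The argument shows that either $A<c_n(E)=\min\{a,n\}$, or $dA<\min\{a,(n+1)d-1\}$ for some $d\ge2$. Conversely, each of these inequalities rules out a stable embedding into $B^{2n}(A)$, by Theorem \ref{thm:main}(i) and Proposition \ref{prop:obs} with $k_1=n$. This is the second formula. \qed

\begin{thebibliography}{CGHS}

\bibitem[BH]{BH} O. Buse and R. Hind, Symplectic embeddings of ellipsoids in dimension greater than four, {\it Geom. Topol.} {\bf 15} (2011), 2091--2110.

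\bibitem[CHLS]{CHLS} K. Cieliebak, H. Hofer, J. Latschev and F. Schlenk, Quantitative symplectic geometry, {\it MSRI Publ.} {\bf 54} (2007), 1--44.

\bibitem[CM]{CM} K. Cieliebak and K. Mohnke, Symplectic hypersurfaces and transversality in Gromov--Witten theory, {\it J. Symplectic Geom.} {\bf 5} (2007), 281--356.

\bibitem[CG]{CG} D. Cristofaro-Gardiner, Symplectic embeddings from concave toric domains into convex ones, {\it J. Diff. Geom.} {\bf 112} (2019), 199--232.

\bibitem[CGHS]{CGHS} D. Cristofaro-Gardiner, R. Hind and K. Siegel, Higher symplectic capacities and the stabilized embedding problem for integral ellipsoids, arXiv:2102.07895.

\bibitem[D]{D} J.-P. Demailly, {\it Complex Analytic and Differential Geometry}, Institut Fourier, Grenoble (2012).

\bibitem[EV]{EV} M. Entov and M. Verbitsky, Unobstructed symplectic packing by ellipsoids for tori and hyperk\"ahler manifolds, {\it Selecta Math.} {\bf 24} (2018), 2625--2649.

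\bibitem[E]{Ev} J. D. Evans, Weighted Seshadri constants and ellipsoid embeddings, arXiv:2605.27574.

\bibitem[F]{F} S. Faisal, Stabilized symplectic embeddings of higher-dimensional ellipsoids, arXiv:2512.08720.

\bibitem[G]{Gu} L. Guth, Symplectic embeddings of polydisks, {\it Invent. Math.} {\bf 172} (2008), 477--489.

\bibitem[GH]{GH} J. Gutt and M. Hutchings, Symplectic capacities from positive $S^1$-equivariant symplectic homology, {\it Algebr. Geom. Topol.} {\bf 18} (2018), 3537--3600.

\bibitem[H]{H} R. Hind, Some optimal embeddings of symplectic ellipsoids, {\it J. Topol.} {\bf 8} (2015), 871--883.

\bibitem[HK]{HK} R. Hind and E. Kerman, New obstructions to symplectic embeddings, {\it Invent. Math.} {\bf 196} (2014), 383--452.

\bibitem[K]{K} J. Koll\'ar, {\it Rational Curves on Algebraic Varieties}, Springer, Berlin (1996).

\bibitem[LW]{LW} F. Luef and X. Wang, Gaussian Gabor frames, Seshadri constants and generalized Buser--Sarnak invariants, {\it Geom. Funct. Anal.} {\bf 33} (2023), 778--823.

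\bibitem[M1]{M} D. McDuff, Symplectic embeddings of $4$-dimensional ellipsoids, {\it J. Topol.} {\bf 2} (2009), 1--22.

\bibitem[M2]{M2} D. McDuff, The Hofer conjecture on embedding symplectic ellipsoids, {\it J. Diff. Geom.} {\bf 88} (2011), 519--532.

\bibitem[MP]{MP} D. McDuff and L. Polterovich, Symplectic packings and algebraic geometry, {\it Invent. Math.} {\bf 115} (1994), 405--429.

\bibitem[MS1]{MS1} D. McDuff and K. Siegel, Ellipsoidal superpotentials and singular curve counts, arXiv:2308.07542.

\bibitem[MS2]{MS2} D. McDuff and K. Siegel, Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing, arXiv:2412.00561.

\bibitem[O]{O} OpenAI, Symplectic ball packings in higher dimensions, preprint (2026), github.com/openai/math.

\bibitem[Si]{S} K. Siegel, Computing higher symplectic capacities I, arXiv:1911.06466.

\bibitem[Su]{Su} D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, {\it Invent. Math.} {\bf 36} (1976), 225--255.

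\end{thebibliography}
\end{document}
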